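\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}

\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\br}[1]{\langle #1 \rangle}
\newenvironment{pf}[1][Proof]{\par\medskip\noindent{\bf #1}:}{\hfill$\Box$\par\medskip}

\title{On A Single Relation In Each Genus Generating\\ Pixton's Tautological Relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\allowdisplaybreaks

\begin{abstract}
Pixton's relations on the moduli spaces $\Mb_{g,n}$ form an infinite family in each genus. We prove that all of them are formal consequences of one relation in each genus. This relation has degree $g+1$ and $2g+2$ markings, and neither number can be lowered. In particular, there are no new Pixton relations with more than $2g+2$ markings. We also prove that Pixton's relations form the smallest system of ideals which contains, for every $g$, some extension to the boundary of the relation $\theta^{g+1}=0$ on Jacobians of smooth curves.
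\end{abstract}

\section{Introduction}

Tautological classes on the moduli space $\Mb_{g,n}$ of stable curves are linear combinations of boundary strata decorated by $\psi$-classes and $\kappa$-classes. Relations among them produce universal equations for Gromov-Witten invariants, and they control the integrable hierarchies of cohomological field theories (see \cite{P} and \cite{BS}). Such relations usually come in infinite families even when the genus is fixed, and one would like to know how many of them are really needed. Relations among boundary strata are generated by the WDVV relation in genus $0$ \cite{Ke}, and by this relation together with Getzler's relation \cite{G} in genus $1$ \cite{Pe}. Dependencies among genus $2$ equations were studied in \cite{L}. In \cite{LW}, Liu and Wang reduced a family of relations conjectured by Buryak and Shadrin to finitely many relations in each genus. That conjecture has since been proved by Blot, Sauvaget and Shadrin \cite{BSS}. Our aim is to find such a reduction for the whole system of Pixton's relations.

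We first describe these relations briefly, leaving precise definitions to Section \ref{sec:prelim}. Let $\cS_{g,n}$ be the strata algebra, i.e.\ the algebra of formal linear combinations of decorated strata, taken modulo the genus $0$ relations. A collection of graded subspaces $I_{g,n}\subset\cS_{g,n}$ is called a {\it closed system} if it is preserved by relabelling markings and by the following operations:
\begin{itemize}
\item multiplication by $\psi$-classes;
\item pull-back and push-forward along forgetful maps;
\item push-forward along gluing maps, with arbitrary classes on the other vertices.
\end{itemize}
It is an {\it ideal system} if moreover each $I_{g,n}$ is an ideal. Pixton \cite{Pi} wrote down classes $\cR^d_{g,n}\in\cS_{g,n}$ of degree $d$, given by explicit sums over dual graphs, and conjectured that they are relations when $3d>g-1+n$. This was proved in cohomology by Pandharipande, Pixton and Zvonkine \cite{PPZ} and in the Chow ring by Janda \cite{J1}. The closed system $P$ generated by these classes is the system of {\it Pixton's relations}, also called $3$-spin relations. Relations outside $P$ were found only very recently (see \cite{CKPPPS} and \cite{O}).

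For $g\geq 1$, set
\[ K_g := \cR^{g+1}_{g,2g+2}\in \cS_{g,2g+2}. \]
Modulo simpler relations, $K_1$ is Getzler's relation (see \cite{P}). Our main result is the following

\begin{thm}\label{thm:one}
Every Pixton relation on $\Mb_{g,n}$, for any $n$ and in any degree, lies in the closed system generated by $K_1,\ldots,K_g$.
\end{thm}

We deduce this from a characterization of $P$ which makes no reference to Pixton's formula. Let $J_{g,n}\subset\cS_{g,n}$ be the span of the decorated strata with no vertex of genus $g$. Working modulo $J$ amounts to restricting to curves with rational tails. Fix a marking $o$, and let $b_{ij}$ be the divisor class, normalized at $o$, which represents the $H^1\otimes H^1$ component of the diagonal for the markings $i$ and $j$ (see equation \eqref{eqn:b}). Define
\[ \Theta_k:=\sum \, b_{i_1j_1}\cdots b_{i_kj_k}\in\cS_{g,2k+1}, \]
where the sum is over all partitions of $\{1,\ldots,2k\}$ into pairs. On curves with rational tails, $\Theta_k$ is up to a constant the multilinear part of the pull-back of $\theta^k$ by Abel-Jacobi maps, where $\theta$ is the theta class of the universal Jacobian. Hence $\Theta_{g+1}$ vanishes there. In cohomology this only expresses the fact that $H^1$ of a smooth curve has dimension $2g$.

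\begin{thm}\label{thm:char}
An ideal system $I$ contains $P$ if and only if for every $g\geq1$ there is a $k\geq 1$ such that $\Theta_k\in I_{g,2k+1}+J_{g,2k+1}$.
\end{thm}

\noindent
Nothing is assumed here about the terms in $J$. So any extensions of the relations $\Theta_{g+1}=0$, whatever their boundary terms are, force all of Pixton's relations with their exact boundary terms. The argument also gives a short new proof that Pixton's relations hold in the Chow ring, using neither virtual classes nor the Givental-Teleman classification (see Remark \ref{rem:chow}).

Following \cite{Pi}, call an element of $P_{g,n}$ {\it old} if it is a sum of products of Pixton relations with classes of positive degree, forgetful pull-backs of Pixton relations, and push-forwards of Pixton relations from the boundary. The quotient of $P_{g,n}$ by the old relations is the space of {\it new relations}. Proposition 2 of \cite{Pi} gives generators for this space, with no bound on $n$.

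\begin{thm}\label{thm:sharp}
Let $g\geq 1$.
\begin{enumerate}
\item[(1)] There are no new relations on $\Mb_{g,n}$ if $n>2g+2$. For $n=2g+2$, the space of new relations is one-dimensional and is spanned by $K_g$.
\item[(2)] $K_g$ does not lie in the ideal system generated by all homogeneous classes which vanish in cohomology and have either genus less than $g$, or genus $g$ and fewer than $2g+2$ markings, or genus $g$ and degree less than $g+1$.
\end{enumerate}
\end{thm}

\noindent
Thus, apart from classes which vanish for dimension reasons, there are only finitely many new relations in each genus. We will also see that the universal equations given by Pixton's relations follow from finitely many of them in each genus (see Remark \ref{rem:univ}).

The idea of producing tautological relations from symplectic invariant theory or from the Jacobian is due to Morita \cite{M}, Randal-Williams \cite{R} and Yin \cite{Y}. Yin observed by computer that his relations reproduce the Faber-Zagier relations in the genera he tested, and one series of Faber-Zagier relations was derived in this way in \cite{DT}. Clader, Grushevsky, Janda and Zakharov \cite{CGJZ} used an extension of $\theta^{g+1}=0$ to $\Mb_{g,n}$ to obtain vanishing theorems. We use the decomposition of the diagonal of a curve in the manner of Petersen, Tavakol and Yin \cite{PTY}. The graph sum $\Omega_g$ below is the shifted $3$-spin theory of \cite{PPZ}, and the view of Pixton's relations as its poles comes from Janda \cite{J2}. The new ingredient is a system of Airy type equations for push-forwards of $\Omega_g$. These equations have no non-zero polar solution once $H^1$ is finite dimensional in the sense of Kimura \cite{Ki}.

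Section \ref{sec:prelim} contains the definitions and notation. In Section \ref{sec:push} we derive the equations for push-forwards of $\Omega_g$. They are used in Section \ref{sec:char} to prove Theorem \ref{thm:char}. Theorems \ref{thm:one} and \ref{thm:sharp} are proved in Sections \ref{sec:one} and \ref{sec:sharp} respectively.

\section{Preliminaries}\label{sec:prelim}

We work over $\mathbb{C}$ with rational coefficients. Markings are labelled by finite sets, and degree always means complex codimension.

\subsection{Strata algebras and closed systems}

For a stable dual graph $\Gamma$ of genus $g$ with set of legs $A$, let $\xi_\Gamma$ be the gluing map to $\Mb_{g,A}$. Consider the vector space whose basis consists of the isomorphism classes of pairs $(\Gamma,\gamma)$, where $\gamma$ is a monomial in the $\psi$-classes of the half edges and the classes $\kappa_r$, $r\geq1$, of the vertices. Such a pair is written as $\xi_{\Gamma*}(\gamma)$. We define $\cS_{g,A}$ to be the quotient of this space by the elements obtained by inserting a relation of $H^*(\Mb_{0,m})$ at a vertex of genus $0$. In particular $\cS_{0,A}=H^*(\Mb_{0,A})$, which is also the Chow ring \cite{Ke}. The part of degree $d$ is denoted by $\cS^d_{g,A}$.

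Let $\pi_B$ be the map forgetting a set $B$ of markings. For $T\subset A$ with $|T|\geq 2$, let $D_T$ be the divisor on which the markings in $T$ lie on a rational tail, and let $\xi_T$ be its gluing map. The excess intersection formula in \cite[Appendix A]{GP}, the string equation, and the formulas
\[ \pi_j^*\psi_i=\psi_i-D_{\{i,j\}},\qquad \pi_j^*\kappa_r=\kappa_r-\psi_j^r,\qquad \pi_{j*}\psi_j^{r+1}=\kappa_r \]
define a product on $\cS_{g,A}$, as well as pull-backs and push-forwards along gluing and forgetful maps. Here $\kappa_0=2g-2+|A|$. These operations obey the usual rules (see \cite[Section 1]{Pi}): they are functorial, pull-backs are ring homomorphisms, the projection formula holds, and $\pi_i^*\pi_{j*}=\pi_{j*}\pi_i^*$ for $i\neq j$.

\begin{rem}
The genus $0$ relations are imposed because these rules need them. For example, the equality $\pi_i^*\pi_j^*\psi_1^2=\pi_j^*\pi_i^*\psi_1^2$ uses the WDVV relation. No other relation is needed, since after matching dual graphs each rule becomes an identity for monomials at one vertex, in which only rational tails are created. In \cite{Pi} and \cite{PPZ}, monomials whose degree at a vertex exceeds the dimension are discarded. We keep them at vertices of positive genus. Modulo genus $0$ relations, the algebra used there is a quotient of ours.
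\end{rem}

\begin{conv}\label{conv}
If $A\subset A'$, a class in $\cS_{g,A}$ and its pull-back to $\cS_{g,A'}$ are denoted by the same symbol. The symbols $\psi_i$, $\kappa_r$ and $D_T$ are exceptions, and always refer to the space under consideration.
\end{conv}

The projection formula gives
\begin{equation}\label{eqn:ops}
\kappa_rX=\pi_{j*}(\psi_j^{r+1}\pi_j^*X),\qquad
\pi_{j*}(D_{\{i,j\}}X)=\pi_{j*}(\psi_iX)-\psi_i\,\pi_{j*}X .
\end{equation}
So a closed system is preserved by the two operations on the left hand sides. Taking $r=0$, we see that it contains $X$ if and only if it contains $\pi_j^*X$.

The ideal system generated by some homogeneous classes $X$ of positive genus is spanned by the classes
\begin{equation}\label{eqn:span}
\xi_{\Gamma*}\big(\pi_{C*}(ZX)\otimes\beta\big),
\end{equation}
where $Z$ is arbitrary, $\pi_{C*}(ZX)$ is placed at one vertex of $\Gamma$, and $\beta$ is an arbitrary class on the other vertices, if there are any. Indeed, the above rules show that this span is an ideal system. Note also that for $g\geq1$ the spaces $J_{g,A}$ are ideals, and they are preserved by forgetful pull-backs and push-forwards.

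\subsection{Pixton's relations}

Let $\phi$ be a variable, and let $\zeta$ denote one of $\pm\sqrt\phi$. Put $a_m=\frac{(6m)!}{(2m)!(3m)!}$ and
\[ L_0(\zeta,z):=\sum_{m\geq0}a_m\Big(\frac{-z}{576\zeta^3}\Big)^m,\qquad
L_1(\zeta,z):=\zeta\sum_{m\geq0}\frac{1+6m}{1-6m}\,a_m\Big(\frac{-z}{576\zeta^3}\Big)^m. \]
Comparing coefficients with the help of $m\,a_m=12(6m-1)(6m-5)\,a_{m-1}$, one gets
\begin{equation}\label{eqn:ode}
z\Big(\partial_\phi-\frac1{4\phi}\Big)L_0=\zeta L_0-L_1,\qquad
z\Big(\partial_\phi-\frac1{4\phi}\Big)L_1=\zeta L_1-\phi L_0 .
\end{equation}
Write $\tilde L_e=L_e(\tilde\zeta,\tilde z)$ for $e=0,1$, and $\log L_0=\sum_{r\geq1}c_r(\zeta)z^r$. The edge factor and the vertex factor are the power series
\[ \cE(\zeta,z;\tilde\zeta,\tilde z):=\frac{\zeta+\tilde\zeta-L_0\tilde L_1-L_1\tilde L_0}{z+\tilde z},\qquad
\Lambda_v:=(2\zeta_v)^{g_v-1}\exp\Big(-\sum_{r\geq1}c_r(\zeta_v)\kappa_r\Big). \]
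For $B\subset A$, let $e_i=1$ if $i\in B$ and $e_i=0$ otherwise, and define
\[ \Omega_g(B):=\sum_\Gamma\frac1{|{\rm Aut}(\Gamma)|}\sum_{\zeta_v=\pm\sqrt\phi}\xi_{\Gamma*}\Big(\prod_v\Lambda_v\prod_{i\in A}L_{e_i}(\zeta_i,\psi_i)\prod_{\{h,h^*\}}\cE(\zeta_h,\psi_h;\zeta_{h^*},\psi_{h^*})\Big). \]
Here $\Gamma$ runs over stable graphs of genus $g$ with legs $A$, a value $\zeta_v$ is chosen for each vertex, $\{h,h^*\}$ runs over the edges, and each leg or half edge receives the value of its vertex. By homogeneity,
\begin{equation}\label{eqn:R}
\Omega_g(B)=\sum_{d\geq0}\phi^{(g-1+|B|-3d)/2}\,\cR^d_g(B),\qquad \cR_g^d(B)\in\cS^d_{g,A}.
\end{equation}
The sum is invariant under $\sqrt\phi\mapsto-\sqrt\phi$, so only integer exponents occur. The class $\cR^d_g(B)$ is $2^g\,576^{-d}$ times the class defined in the introduction of \cite{PPZ}.

We need two properties which hold for any graph sum of Givental type. They are proved in \cite[Section 2]{PPZ} by calculations which use only the rules above. First, if $j\notin A$, then $\pi_j^*$ takes the class $\Omega_g(B)$ for $A$ to the class $\Omega_g(B)$ for $A\cup\{j\}$. So omitting $A$ from the notation agrees with Convention \ref{conv}. Second,
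\begin{equation}\label{eqn:split}
\xi_\Gamma^*\,\Omega_g(B)=\sum\,\bigotimes_v\Omega_{g_v}(B_v).
\end{equation}
This sum is over all choices of one half edge in each edge of $\Gamma$, and $B_v$ consists of the chosen half edges and the legs in $B$ which are attached to $v$.

We call $\cR^d_g(B)$ a {\it basic relation} if its exponent in equation \eqref{eqn:R} is a negative integer. The class $\cR^d_{g,n}$ of the introduction is $\cR^d_g(\{1,\ldots,n\})$, with extra markings added if stability requires it. Let $P$ be the closed system generated by the basic relations. By \cite[Section 3]{PPZ} and \cite[Proposition 1]{Pi}, this is the system of relations introduced by Pixton.

\subsection{Diagonal classes}

Let $g\geq1$. For $i,j\in A$, not necessarily distinct, and a new marking $l$, set
\[ \Delta_{ij}:=\sum_{T\ni i,j}D_T-\delta_{ij}\psi_i,\qquad \bar\kappa_r:=\pi_{l*}(-\Delta_{ll})^{r+1}. \]
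These classes are compatible with forgetful pull-backs. Let $\cC_A\subset\cS_{g,A}$ be the subalgebra which they generate. For $t\in T\subset A$, we use $t$ as the label of the node on the genus $g$ side of $D_T$. Then
\begin{equation}\label{eqn:res}
\xi_T^*f=f|_{T\to t}\otimes1\qquad\mbox{for } f\in\cC_A,
\end{equation}
where $f|_{T\to t}$ is obtained by replacing every marking in $T$ by $t$. It is enough to check this on generators. The only case which is not immediate is $\Delta_{ij}$ with $i,j\in T$. There the contribution of the rational tail, whose node we call $*$, is $-\psi_*-\delta_{ij}\psi_i+\sum_{i,j\in T'\subsetneq T}D_{T'}$, which is zero by the standard genus $0$ relations.

For $i\neq j$ we have $\pi_{i*}\Delta_{ij}=1$. So equation \eqref{eqn:res} gives
\begin{equation}\label{eqn:subst}
\Delta_{ij}f=\Delta_{ij}\,f|_{i\to j},\qquad \pi_{i*}(\Delta_{ij}f)=f|_{i\to j}.
\end{equation}
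In particular the algebras $\cC_A$ are preserved by forgetful push-forwards. Now let $Y=\xi_{T*}(Y'\otimes\alpha)\in\cS_{g,A}$ and $f\in\cC_{A'}$ with $A'\supset A$. The pull-back of $Y$ is a sum of push-forwards from divisors $D_{T'}$ with $T'\supset T$. Hence
\begin{equation}\label{eqn:collapse}
fY=f|_{T\to t}\,Y,\qquad \pi_{T\setminus\{t\}*}(fY)=\Big(\int\alpha\Big)\,f|_{T\to t}\,Y',
\end{equation}
where the integral is taken over $\Mb_{0,T\cup\{*\}}$.

Fix a marking $o$ and define
\begin{equation}\label{eqn:b}
\omega:=-\Delta_{oo},\qquad p_i:=\Delta_{io}-\Delta_{oo},\qquad b_{ij}:=\Delta_{ij}-\Delta_{io}-\Delta_{jo}+\Delta_{oo}.
\end{equation}
Note that $p_o=b_{oj}=0$. If $i$ is different from $o$, $j$ and $l$, equation \eqref{eqn:subst} gives
\begin{equation}\label{eqn:brules}
p_i^2=\omega p_i,\quad \Delta_{io}b_{ij}=0,\quad \pi_{i*}p_i=1,\quad \pi_{i*}b_{ij}=0,\quad \pi_{i*}(b_{ij}b_{il})=b_{jl}.
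\end{equation}
For a set $S$ of $2k$ markings other than $o$, a {\it matching monomial} is a product $b_{i_1j_1}\cdots b_{i_kj_k}$ in which each element of $S$ occurs once. Let $\Theta(S)$ be the sum of all of them, so that $\Theta_k=\Theta(\{1,\ldots,2k\})$.

\section{Computing push-forwards of $\Omega_g$}\label{sec:push}

Fix $g\geq1$ and a set of markings $A$ containing $o$. Introduce commuting variables $y$ and $x_a$ for $a\in A$. Given a monomial $F=x_{a_1}\cdots x_{a_r}y^s$, choose a set $B=\{i_1,\ldots,i_{r+s}\}$ of new markings and put
\[ \br{F}:=\pi_{B*}\big(\Delta_{a_1i_1}\cdots\Delta_{a_ri_r}\,\Omega_g(B)\big)\ \in\ \prod_{d\geq0}\cS^d_{g,A}[\phi,\phi^{-1}]. \]
We extend this bracket $\cC_A$-linearly to polynomials with coefficients in $\cC_A$. It is compatible with enlarging $A$. By equation \eqref{eqn:subst}, for $a\neq o,c$,
\begin{equation}\label{eqn:brsubst}
\pi_{a*}\big(\Delta_{ac}\br F\big)=\br{F|_{a\to c}}.
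\end{equation}
The goal of this section is the following proposition. It is an identity in the strata algebra, and no relation of positive genus is used.

\begin{prop}\label{prop:airy}
Let $\delta_a:=\partial_y+\sum_{c\in A}\Delta_{ac}\,\partial_{x_c}$. For every polynomial $F$ and every $a\in A$,
\begin{align}
\br{yF}&=\partial_\phi\br F, \label{eqn:y}\\
\br{x_a^2F}&=\phi\br F+\br{\delta_aF}. \label{eqn:airy}
\end{align}
\end{prop}

We begin with two lemmas. The first one is the usual compatibility of a graph sum with a shift of the base point. We include a proof since we need it at the level of strata algebras.

\begin{lem}\label{lem:der}
For all $g\geq0$, $B\subset A$ and $j\notin A$ with $2g-2+|A|>0$, we have $\pi_{j*}\Omega_g(B\cup\{j\})=\partial_\phi\Omega_g(B)$.
\end{lem}

\begin{pf}
A stable graph with legs $A\cup\{j\}$ is obtained from a stable graph $\Gamma$ with legs $A$ by attaching $j$ either to a vertex, or to a new trivalent vertex of genus $0$ inserted in a leg or in an edge. This correspondence is compatible with the automorphism factors.

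Suppose $j$ is attached to a vertex $v$ which has $n_v$ half edges in $\Gamma$, including legs. The new vertex factor is $\pi_j^*\Lambda_v/L_0(\zeta_v,\psi_j)$. By equation \eqref{eqn:ode},
\[ \frac{L_1}{L_0}=\zeta+z\Big(\frac1{4\phi}-\sum_{r\geq1}(\partial_\phi c_r)z^r\Big). \]
Put $z=\psi_j$ and apply $\pi_{j*}$. By the string equation, the term $\zeta$ acts on each half edge at $v$ in turn by $\zeta\nabla$, where $\nabla_zf:=(f(z)-f(0))/z$. The remaining terms multiply by
\[ \frac{2g_v-2+n_v}{4\phi}-\sum_{r\geq1}(\partial_\phi c_r)\kappa_r=\frac{\partial_\phi\Lambda_v}{\Lambda_v}+\frac{n_v}{4\phi}. \]
So we obtain the derivative of $\Lambda_v$, together with the operator $\frac1{4\phi}+\zeta\nabla$ at each half edge.

A new trivalent vertex with value $\eta=\pm\sqrt\phi$ carrying $j$ has weight $(2\eta)^{-1}L_1(\eta,0)=\frac12$. It therefore remains to check that
\begin{align*}
\partial_\phi L_e&=\frac{L_e}{4\phi}+\zeta\nabla_zL_e+\frac12\sum_\eta\eta^e\,\cE(\zeta,z;\eta,0)\qquad(e=0,1),\\
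\partial_\phi\cE&=\frac{\cE}{2\phi}+\zeta\nabla_z\cE+\tilde\zeta\nabla_{\tilde z}\cE+\frac12\sum_\eta\cE(\zeta,z;\eta,0)\,\cE(\eta,0;\tilde\zeta,\tilde z).
\end{align*}
Since $z\,\cE(\zeta,z;\eta,0)=\eta(1-L_0)+\zeta-L_1$, the first line is equation \eqref{eqn:ode}. The last term of the second line is
\[ \frac{\phi(1-L_0)(1-\tilde L_0)+(\zeta-L_1)(\tilde\zeta-\tilde L_1)}{z\tilde z}, \]
so the right hand side of that line equals
\[ \Big(\frac1{2\phi}+\frac\zeta z+\frac{\tilde\zeta}{\tilde z}\Big)\cE+\frac{L_1\tilde L_1+\phi L_0\tilde L_0-\phi-\zeta\tilde\zeta}{z\tilde z}. \]
Differentiating the definition of $\cE$ by equation \eqref{eqn:ode} gives the same expression.
\end{pf}

\begin{lem}\label{lem:g0}
The integral of $\Omega_0(B)$ over $\Mb_{0,A}$ equals $1$, $\phi$, $1$ when $(|A|,|B|)$ is $(3,1)$, $(3,3)$, $(4,4)$ respectively, and it is zero otherwise. No negative power of $\phi$ occurs in $\Omega_0(B)$.
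\end{lem}

\begin{pf}
For $|A|=3$ the class is $\frac12\sum_\zeta\zeta^{|B|-1}$. Let $|A|\geq4$. If $B\neq A$, the class is a pull-back and has integral zero. If $B=A$, the integral is $\partial_\phi^{|A|-3}\phi$ by Lemma \ref{lem:der}. By equation \eqref{eqn:split}, the integral of $\Omega_0(B)$ over any stratum is now a polynomial in $\phi$. The strata span the homology of $\Mb_{0,A}$ by \cite{Ke}, so the last assertion follows.
\end{pf}

\begin{pf}[Proof of Proposition \ref{prop:airy}]
Equation \eqref{eqn:y} follows from Lemma \ref{lem:der} and the projection formula.

For equation \eqref{eqn:airy}, let $F$ be a monomial and write $\br F=\pi_{B*}(f\,\Omega_g(B))$ as in the definition. Take two new markings $i,j$ and put $B'=B\cup\{i,j\}$. Since $\Delta_{ai}\Delta_{aj}=\Delta_{ai}\Delta_{ij}$,
\[ \br{x_a^2F}=\pi_{B'*}\big(f\Delta_{ai}\cdot\Delta_{ij}\Omega_g(B')\big). \]
We compute $\Delta_{ij}\Omega_g(B')$ in $\cS_{g,B'}$. By equation \eqref{eqn:split}, it is the sum over all $T$ with $i,j\in T\subset B'$ of
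\[ \xi_{T*}\Big(\Omega_g(B\setminus T)\otimes\Omega_0(T\cup\{*\})+\Omega_g\big((B\setminus T)\cup\{i\}\big)\otimes\Omega_0(T)\Big), \]
where $i$ labels the node on the genus $g$ side. Now apply equation \eqref{eqn:collapse} and Lemma \ref{lem:g0}. The second summand never contributes. The first one contributes with coefficient $\phi$ if $T=\{i,j\}$, with coefficient $1$ if $T=\{i,j,l\}$, and not at all otherwise. The class $\Omega_g(B\setminus T)$ is a pull-back along $\pi_i$, so equation \eqref{eqn:subst} removes the marking $i$ and gives
\[ \br{x_a^2F}=\phi\br F+\sum_{l\in B}\pi_{B\setminus\{l\}*}\big(f|_{l\to a}\,\Omega_g(B\setminus\{l\})\big). \]
The term indexed by $l$ is obtained from $\br F$ by replacing the corresponding factor $x_c$ by $\Delta_{ac}$, or the corresponding factor $y$ by $1$. So the last sum is $\br{\delta_aF}$.
\end{pf}

We will use these equations after the change of variables
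\[ u_a:=x_a-x_o-p_a\,y\qquad(a\neq o). \]
In the definition of the bracket, a factor $u_a$ corresponds to a marking $i\in B$ with the factor $b_{ai}$. Moreover
\begin{equation}\label{eqn:deltau}
\delta_au_c=b_{ac},\qquad \delta_ou_c=0,\qquad \delta_ax_o=\Delta_{ao}.
\end{equation}

\section{Proof of Theorem \ref{thm:char}}\label{sec:char}

The two directions of the theorem come from the following two propositions.

\begin{prop}\label{prop:key}
Let $I$ be an ideal system and let $g,k\geq1$. Suppose that $\Theta(S)\,\cR\in I$ for every basic relation $\cR\in\cS_{g,A}$, every $A$ containing $o$, and every $S\subset A\setminus\{o\}$ with $|S|=2k$. Then all basic relations of genus $g$ lie in $I$.
\end{prop}

For $Y\in\cS_{g,B\cup\{o\}}$, take a new marking $i'$ for each $i\in B$ and define
\[ Y^\flat:=\pi_{B*}\Big(Y\prod_{i\in B}b_{ii'}\Big), \]
where afterwards each $i'$ is renamed $i$. This operation preserves degrees, the ideals $J$, and every ideal system. It is idempotent by equation \eqref{eqn:brules}.

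\begin{prop}\label{prop:K}
For $g\geq1$, we have $K_g^\flat\equiv\frac12\Theta_{g+1}$ modulo $J$.
\end{prop}

\subsection{Vanishing of the polar part}

\begin{lem}\label{lem:per}
Given $k$, there is an $N$ with the following property. If $U$ and $B$ are disjoint sets of $n\geq N$ markings other than $o$, then
\[ \sum_{\sigma}\prod_{a\in U}b_{a\,\sigma(a)}, \]
where $\sigma$ runs over all bijections $U\to B$, lies in the ideal generated by the classes $\Theta(S)$ with $S\subset U\cup B$ and $|S|=2k$.
\end{lem}

\begin{pf}
Let $\mathfrak a\subset\Q[\alpha,\beta,\gamma]$ be the ideal generated by the coefficients of $(\alpha s^2+2\beta st+\gamma t^2)^k$ as a polynomial in $s,t$. Its only complex zero is the origin. So there is an $N$ such that $\beta^n\in\mathfrak a$ for $n\geq N$. Take commuting variables $\epsilon_i$, $i\in U\cup B$, with $\epsilon_i^2=0$. For $\alpha,\beta,\gamma$, substitute the sums of $b_{ij}\epsilon_i\epsilon_j$ over $U\times U$, $U\times B$, $B\times B$ respectively. The generators of $\mathfrak a$ become linear combinations of the elements $\Theta(S)\prod_{i\in S}\epsilon_i$. The coefficient of $\prod_{i\in U\cup B}\epsilon_i$ in $\beta^n$ becomes $n!$ times the sum in the lemma.
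\end{pf}

\begin{pf}[Proof of Proposition \ref{prop:key}]
Write $X\sim X'$ if, in each degree, the coefficients of all negative powers of $\phi$ in $X-X'$ lie in $I$. This equivalence is preserved by multiplication by $\phi$ and by classes of the strata algebra, by $\partial_\phi$, and by forgetful pull-backs and push-forwards. We are given that $\Theta(S)\,\Omega_g(B)\sim0$, and we want to show that $\Omega_g(B)\sim0$.

We first prove, by descending induction on $n\geq 0$, that
\begin{equation}\label{eqn:claim}
\br{u_1\cdots u_n\,x_o^m}\sim0\qquad\mbox{for all } m\geq0.
\end{equation}
This bracket is a push-forward of the product of $\Omega_g$ with $b_{1i_1}\cdots b_{ni_n}$ and $m$ further diagonal classes. It does not change if we average over all permutations of $i_1,\ldots,i_n$. So equation \eqref{eqn:claim} holds for $n\geq N$ by Lemma \ref{lem:per}.

Assume that it holds for all integers larger than $n$. By equations \eqref{eqn:brsubst} and \eqref{eqn:y}, we then have $\br F\sim0$ for every monomial $F$ in $x_o$, $y$ and the $u_a$ which has more than $n$ factors $u_a$, distinct or not. Put $F_m=u_1\cdots u_nx_o^m$ and $\rho_m=\br{F_m}$. Equation \eqref{eqn:airy} for $a=o$ reads
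\begin{equation}\label{eqn:rec1}
\rho_{m+2}=\phi\rho_m-m\,\omega\rho_{m-1}.
\end{equation}
Now let $a$ be a new marking. By equation \eqref{eqn:brules},
\[ x_a^2-x_o^2=p_a(2x_oy+\omega y^2)+\mbox{terms divisible by } u_a. \]
Subtracting equation \eqref{eqn:rec1} from equation \eqref{eqn:airy} for $a$ and $F_m$, we get
\[ p_a\big(2\partial_\phi\rho_{m+1}+\omega\,\partial_\phi^2\rho_m\big)\sim m\,p_a\rho_{m-1}+\sum_{c=1}^nb_{ac}\br{F_m/u_c}. \]
All brackets here are pull-backs along $\pi_a$. Since $\pi_{a*}p_a=1$ and $\pi_{a*}b_{ac}=0$, pushing forward gives
\begin{equation}\label{eqn:rec2}
2\partial_\phi\rho_{m+1}+\omega\,\partial_\phi^2\rho_m\sim m\rho_{m-1}.
\end{equation}
Take $m=0$ and $m=1$, and use $\rho_2=\phi\rho_0$. We obtain
\[ 2\partial_\phi\rho_1\sim-\omega\,\partial_\phi^2\rho_0,\qquad (2\phi\,\partial_\phi+1)\rho_0\sim\tfrac12\,\omega^2\,\partial_\phi^3\rho_0 . \]
The operator $2\phi\,\partial_\phi+1$ multiplies each integer power $\phi^r$ by $2r+1\neq0$, while $\omega$ has degree $1$. By induction on the degree, the second formula therefore implies $\rho_0\sim0$. The first formula then implies $\rho_1\sim0$, and equation \eqref{eqn:rec1} gives $\rho_m\sim0$ for all $m$. This proves equation \eqref{eqn:claim}. It follows as above that $\br F\sim0$ for every polynomial $F$.

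Finally we show that $\Omega_g(B)\sim0$ by induction on $n=|B|$. Let $i\in B$, and let $a$ be a new marking. In $\cS_{g,B\cup\{a\}}$, the class $\Delta_{ai}$ is the sum of $D_{\{a,i\}}$ and of divisors $D_T$ with $|T\cap B|\geq2$. For the latter, $D_T\,\Omega_g(B)\sim0$ by equation \eqref{eqn:split}, Lemma \ref{lem:g0} and the induction hypothesis. Hence
\[ \pi_{i*}\big(\Delta_{ai}\Omega_g(B)\big)\sim\pi_{i*}\big(D_{\{a,i\}}\Omega_g(B)\big)=\Omega_g\big((B\setminus\{i\})\cup\{a\}\big). \]
Applying this to each element of $B$ in turn, we get
\[ \Omega_g(\{1,\ldots,n\})\sim\br{x_1\cdots x_n}\sim0. \]
This also covers the initial case $n=0$, where the first equivalence is the definition of $\br1$.
\end{pf}

\subsection{Computing $K_g^\flat$}

Modulo strata with at least one edge, we have $\Delta_{ii}=-\psi_i$ and $\bar\kappa_r=\kappa_r-\sum_i\psi_i^r$. By induction on the valence of the genus $g$ vertex, $\cS_{g,A}$ is therefore spanned modulo $J$ by the classes
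\begin{equation}\label{eqn:rt}
\xi_{\Gamma*}\Big(f\otimes\bigotimes_T\alpha_T\Big).
\end{equation}
Here $\Gamma$ consists of a vertex of genus $g$ and rational tails carrying disjoint sets $T\subset A$, $f$ is a monomial in the $\Delta_{ii}$ and the $\bar\kappa_r$ with $r\geq 1$, and the $\alpha_T$ are homogeneous genus $0$ classes.

\begin{lem}\label{lem:flat}
Let $Y\in\cS^d_{g,B\cup\{o\}}$. If $2d<|B|$, then $Y^\flat\in J$. If $2d=|B|$, then modulo $J$ the class $Y^\flat$ is a linear combination of matching monomials.
\end{lem}

\begin{pf}
We may assume that $Y$ has the form \eqref{eqn:rt} and $Y^\flat\neq0$. Apply equation \eqref{eqn:collapse} to each tail. No $T$ contains $o$, because $b_{oi'}=0$. Each $\alpha_T$ must have degree $|T|-2$, so each tail contributes $|T|-1\geq|T|/2$ to $d$. If $i\in B$ lies on the genus $g$ vertex, then $\Delta_{ii}$ must occur in $f$, because $\pi_{i*}b_{ii'}=0$. Hence $2d\geq|B|$. Equality requires that $f=1$ and that the tails partition $B$ into pairs. In that case $Y^\flat$ is a multiple of a matching monomial by equation \eqref{eqn:brules}.
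\end{pf}

\begin{pf}[Proof of Proposition \ref{prop:K}]
Let $F$ be a monomial in $x_o$, $y$ and the $u_a$ with $n$ factors $u_a$. If these factors are distinct, $\br F$ has the form $Y^\flat$ with $|B|=n$. By Lemma \ref{lem:flat} and equation \eqref{eqn:brsubst}, in all cases
\begin{equation}\label{eqn:low}
\br F \mbox{ lies in $J$ in degrees less than } n/2.
\end{equation}
For $|S|=2k$, let $\tau_m(S)$ be the degree $k$ part of $\br{x_o^m\prod_{i\in S}u_i}$, taken modulo $J$. Equation \eqref{eqn:airy} for $a=o$ and statement \eqref{eqn:low} give $\tau_{m+2}(S)=\phi\,\tau_m(S)$.

Next fix $c\in S$. Take equation \eqref{eqn:airy} in degree $k$, for a new marking $a$ and for $F=x_o^m\prod_{i\in S\setminus\{c\}}u_i$, and expand
\[ x_a^2=(x_o+p_ay)^2+2x_ou_a+2p_ayu_a+u_a^2 . \]
The last two terms contribute elements of $J$ by \eqref{eqn:low}. Multiply by $b_{ac}$ and apply $\pi_{a*}$. By equation \eqref{eqn:brules}, this kills the first term, the term $\phi\br F$, and the part of $\br{\delta_aF}$ which contains $\Delta_{ao}$. What remains is
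\[ 2\tau_{m+1}(S)=\sum_{i\in S\setminus\{c\}}b_{ci}\,\tau_m(S\setminus\{c,i\}). \]
The initial value is $\tau_m(\emptyset)=\sum_\zeta(2\zeta)^{g-1}\zeta^m$. The two recursions therefore give
\[ \tau_m(S)=\Theta(S)\sum_{\zeta=\pm\sqrt\phi}(2\zeta)^{g-1-k}\zeta^m . \]
For $k=g+1$ and $m=0$, the left hand side is $\phi^{-1}K_g^\flat$ and the right hand side is $(2\phi)^{-1}\Theta_{g+1}$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{thm:char}]
If $I$ contains $P$, then it contains $K_g^\flat$. So $\Theta_{g+1}\in I+J$ by Proposition \ref{prop:K}.

For the converse, we show by induction on $g$ that all basic relations of genus $g$ lie in $I$. Those of genus $0$ are zero by Lemma \ref{lem:g0}. Let $\cR$ be a basic relation of genus $g\geq1$. By equation \eqref{eqn:split}, each term of $\xi_\Gamma^*\cR$ has a basic relation at some vertex. If $\Gamma$ has no vertex of genus $g$, the induction hypothesis gives
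\[ \xi_{\Gamma*}(\gamma)\cdot\cR=\xi_{\Gamma*}(\gamma\cdot\xi_\Gamma^*\cR)\in I. \]
Thus $J\cdot\cR\subset I$. Since $\Theta(S)\in I+J$ for $|S|=2k$, we get $\Theta(S)\,\cR\in I$, and Proposition \ref{prop:key} applies.
\end{pf}

\begin{rem}\label{rem:chow}
Proposition \ref{prop:key} reproves the theorem of \cite{PPZ} and \cite{J1} that Pixton's relations hold. Let $I$ be the kernel of the map to the Chow rings. On curves with rational tails, the Abel-Jacobi map given by $\sum_in_i([i]-[o])$ pulls $\theta$ back to $-\frac12\sum_{i,j}n_in_jb_{ij}$. By the theorem of Deninger and Murre \cite{DM}, $\theta^{g+1}=0$ in the Chow ring (see \cite[Section 2]{CGJZ}). Taking the coefficient of $n_1\cdots n_{2g+2}$, we see that $\Theta_{g+1}$ is a sum of push-forwards of Chow classes along graphs with no vertex of genus $g$. By induction on $g$, a basic relation of genus $g$ pulls back to zero along such a graph. So the hypothesis of Proposition \ref{prop:key} holds. We do not need to know that these boundary classes are tautological.
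\end{rem}

\section{Proof of Theorem \ref{thm:one}}\label{sec:one}

Call a basic relation $\cR^d_g(B)$ {\it small} if $g\geq1$ and $d\leq g+1$. Since $3d\geq g+1+|B|$, a small relation has $|B|\leq2g+2$, with equality only for $K_g$. So up to pull-back and relabelling there are finitely many small relations in each genus.

\begin{lem}\label{lem:small}
Every small relation of genus $g$ lies in the closed system generated by $K_g$.
\end{lem}

\begin{pf}
For distinct $i,j\notin B$, equation \eqref{eqn:split} and Lemmas \ref{lem:der} and \ref{lem:g0} give
\begin{align*}
\pi_{j*}\big(D_{\{i,j\}}\,\cR^d_g(B\cup\{i,j\})\big)&=\cR^d_g(B),\\
\pi_{j*}\,\cR^{d+1}_g(B\cup\{j\})&=\frac{g-1+|B|-3d}2\,\cR^d_g(B).
\end{align*}
By equation \eqref{eqn:ops}, we may therefore pass from the pair $(d,|B|+2)$ to $(d,|B|)$ inside a closed system. We may also pass from $(d+1,|B|+1)$ to $(d,|B|)$ if the latter pair gives a basic relation.

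Let $\cR^d_g(B)$ be small and put $r=g+1-d$. The pairs $(d+s,|B|+s)$ with $0\leq s\leq r$ all give basic relations. The last of them is $(g+1,|B|+r)$, so $|B|+r$ is even and at most $2g+2$. We reach this pair from $(g+1,2g+2)$ by steps of the first kind, and then reach $(d,|B|)$ by $r$ steps of the second kind.
\end{pf}

\begin{pf}[Proof of Theorem \ref{thm:one}]
Let $G$ be the closed system and $I$ the ideal system generated by all $K_g$. By Proposition \ref{prop:K} and Theorem \ref{thm:char}, we have $G\subset P\subset I$.

By the description \eqref{eqn:span} of $I$, the inclusion $I\subset G$ follows if $ZK_g\in G$ for all $g$ and all $Z=\xi_{\Gamma*}(\gamma)$, with any number of markings. We prove this by induction on $g$. The induction hypothesis implies $G=P=I$ in genera less than $g$. By equation \eqref{eqn:split}, each term of $\xi_\Gamma^*K_g$ has at some vertex a basic relation of degree at most $g+1$. If this vertex has genus less than $g$, that relation lies in $G$ by induction. Otherwise it is small, and it lies in $G$ by Lemma \ref{lem:small}. Since $G$ is preserved by multiplication by $\psi$-classes and $\kappa$-classes,
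\[ ZK_g=\xi_{\Gamma*}(\gamma\cdot\xi_\Gamma^*K_g)\in G. \]
Hence $G=P=I$. None of the operations of a closed system lowers the genus, so only $K_1,\ldots,K_g$ are needed for $P_{g,n}$.
\end{pf}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

We treat part (2) first, since it is needed for the case $n=2g+2$ of part (1).

\subsection{Minimality of $K_g$}

Let $\mathcal Y$ be the set of classes in the spaces $\cS^d_{g,n}$ with $n\leq2g+1$ or $d\leq g$ which vanish in cohomology. Let $A=\{o,1,\ldots,2g+2\}$.

\begin{lem}\label{lem:min}
Let $Y\in\mathcal Y$ have a set of markings $B$ disjoint from $A$, and let $f\in\cC_{A\cup B}$ be homogeneous. If $X=\pi_{B*}(fY)$ has degree $g+1$, then $X^\flat\in J$.
\end{lem}

\begin{pf}
Write $\flat_i$ for the operation $\flat$ applied at the single marking $i$. By equation \eqref{eqn:subst},
\[ f=f|_{i\to o}+p_i\,\pi_{i*}f+\flat_i f . \]
Use this decomposition for every $i\in B$, and in each resulting term let $U\subset B$ be the set of markings where the third summand was taken. Then $X^\flat$ is a sum of classes $\pi_{U*}(F^\flat W)$ with $F\in\cC_{A\cup U}$ and
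\[ W=\pi_{B\setminus U*}\Big(Y\prod_{i\in V}p_i\Big)\in\cS_{g,U\cup\{o\}},\qquad V\subset B\setminus U. \]
The class $W$ vanishes in cohomology, and $\deg W\leq\deg Y$. The operation $\flat$ is idempotent and its kernel $\prod b_{ii'}$ is symmetric, so $\pi_{U*}(F^\flat W)=\pi_{U*}(F^\flat W^\flat)$.

We have $\deg F+\deg W=g+1+|U|$. By Lemma \ref{lem:flat}, our term lies in $J$ unless $\deg F\geq g+1+|U|/2$ and $\deg W\geq|U|/2$. So we may assume $|U|=2\deg W$. Either condition in the definition of $\mathcal Y$ now gives $|U|\leq2g$. Modulo $J$, the class $W^\flat$ is a linear combination of matching monomials on $U$.

Restrict to the fibre of $\pi_U$ over a smooth pointed curve $(C,o)$. This fibre maps birationally onto $C^U$, and $b_{ij}$ becomes the pull-back of the $H^1\otimes H^1$ component of the diagonal. The matching monomials are linearly independent there. To see this, place $|U|/2\leq g$ distinct pairs of a symplectic basis of $H^1(C)$ on the pairs of a given matching; the resulting class pairs non-trivially with that matching monomial only. Since $W^\flat$ vanishes in cohomology, all its coefficients are zero and $W^\flat\in J$.
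\end{pf}

\begin{pf}[Proof of Theorem \ref{thm:sharp} (2)]
Suppose that $K_g$ lies in the ideal system in question, and write it as a sum of classes \eqref{eqn:span}. Generators of lower genus contribute elements of $J$. If $\Gamma$ has a vertex of genus $g$, a class $\xi_{\Gamma*}(X\otimes\beta)$ with $X$ at this vertex is the product of $\xi_{\Gamma*}(1\otimes\beta)$ and a pull-back of $X$. So modulo $J$, the class $K_g$ is a sum of classes $\pi_{C*}(ZY)$ with $Y\in\mathcal Y$ and $Z$ of the form \eqref{eqn:rt}.

Restrict $Y$ to the stratum of $Z$. By the K\"unneth formula for the genus $0$ factors, the result is a sum of tensors whose genus $g$ factors are pull-backs of elements of $\mathcal Y$. In $(\pi_{C*}(ZY))^\flat$ all markings of $ZY$ are forgotten. We remove the rational tails by equation \eqref{eqn:collapse}, and then push forward along the markings on which the element of $\mathcal Y$ does not depend. This writes $(\pi_{C*}(ZY))^\flat$ as a sum of classes $X$ as in Lemma \ref{lem:min}. Since $\flat$ is idempotent, we get $K_g^\flat\in J$. Hence $\Theta_{g+1}\in J$ by Proposition \ref{prop:K}.

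On the other hand, consider the undecorated graph with rational tails $\{1,2\}$, \ldots, $\{2g+1,2g+2\}$ and with $o$ on the genus $g$ vertex. It does not occur in any of the genus $0$ relations, so its coefficient is a well defined linear function on $\cS_{g,A}$. This function vanishes on $J$ and takes the value $1$ on $\Theta_{g+1}$, a contradiction.
\end{pf}

\subsection{New relations}

We write $\psi^{\mathbf q}$ for a monomial in the $\psi$-classes of the markings.

\begin{lem}\label{lem:D}
Let $\cR\in\cS_{g,A\cup C}$ be a small relation, and let $Z$ be a monomial in the $\psi_i$ and the $D_T$ with at least one factor $D_T$. Then $\pi_{C*}(Z\cR)$ is a linear combination of classes
\begin{equation}\label{eqn:gen}
\xi_{\Gamma*}\big(\pi_{C'*}(\psi^{\mathbf q}\cR')\otimes\beta\big)
\end{equation}
with $\cR'$ small of genus $g$, in which either $\Gamma$ has an edge or $|C'|<|C|$.
\end{lem}

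\begin{pf}
The class $Z$ is a combination of $\psi$-decorated graphs which have a vertex of genus $g$ and at least one edge. By equation \eqref{eqn:split} and Lemma \ref{lem:g0}, the pull-back of $\cR$ along such a graph is a sum of tensor products of small relations and genus $0$ classes. Forgetting $C$ gives classes of the form \eqref{eqn:gen}. The genus $g$ vertex had valence less than $|A|+|C|$. So if no edge survives, then $|C'|<|C|$.
\end{pf}

\begin{prop}\label{prop:span}
$P$ is spanned by the classes \eqref{eqn:gen}, where $\Gamma$ is any stable graph and $\cR'$ is a small relation of any genus.
\end{prop}

\begin{pf}
If $\psi^{\mathbf q}$ is replaced by an arbitrary polynomial in the $\psi_i$ and the $D_T$, these classes span a closed system, since such polynomials are preserved by forgetful pull-backs. This system contains every $K_g$, so it contains $P$ by Theorem \ref{thm:one}. Lemma \ref{lem:D} removes the factors $D_T$.
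\end{pf}

\begin{rem}\label{rem:univ}
When relations are translated into identities among correlators, pull-backs and the factor $\psi^{\mathbf q}$ add insertions and descendants, $\pi_{C'*}$ sets some insertions equal to the unit, and $\xi_{\Gamma*}$ contracts with other correlators. So Proposition \ref{prop:span} says that the universal equations of the small relations, with arbitrary descendant insertions, imply those of all Pixton relations.
\end{rem}

\begin{pf}[Proof of Theorem \ref{thm:sharp} (1)]
Let $|A|=n\geq2g+2$. A class \eqref{eqn:gen} is old if $\Gamma$ has an edge. By Proposition \ref{prop:span}, it remains to consider
\[ X=\pi_{C*}\big(\psi^{\mathbf q}\,\cR^d_g(B)\big)\in\cS_{g,A} \]
with $\cR_g^d(B)$ small and $B\subset A\cup C$. We show by induction on $|C|$ that $X$ is old, up to a multiple of $K_g$ in the case $n=2g+2$.

Suppose that there is a marking $i\in A\setminus B$. The difference between $\psi^{\mathbf q}$ and $\pi_C^*(\psi_i^{q_i})\cdot\pi_i^*(\prod_{j\neq i}\psi_j^{q_j})$ is a combination of monomials $Z$ as in Lemma \ref{lem:D}. By that lemma and the induction hypothesis, we may replace $X$ by
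\[ \psi_i^{q_i}\cdot\pi_i^*\,\pi_{C*}\Big(\prod_{j\neq i}\psi_j^{q_j}\,\cR^d_g(B)\Big), \]
which is old.

Otherwise $A\subset B$. Since $|B|\leq2g+2$, this forces $n=2g+2$ and $\cR^d_g(B)=K_g$. Then $X=K_g\cdot\pi_{C*}(\psi^{\mathbf q})$, which is either old or a rational multiple of $K_g$.

Finally, every old relation of degree $g+1$ on $\Mb_{g,2g+2}$ lies in the ideal system described in part (2). Hence $K_g$ is not old.
\end{pf}

\begin{thebibliography}{CKPPPS}

\bibitem[BSS]{BSS} X. Blot, A. Sauvaget and S. Shadrin, {\it The master relation for polynomiality and equivalences of integrable systems}, arXiv:2406.16632.

\bibitem[BS]{BS} A. Buryak and S. Shadrin, {\it Tautological relations and integrable systems}, arXiv:2210.07552.

\bibitem[CKPPPS]{CKPPPS} S. Canning, B. Kong, R. Pandharipande, D. Petersen, A. Pixton and J. Schmitt, {\it A new tautological relation on $\Mb_{2,14}$ in cohomology}, arXiv:2611.17536.

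\bibitem[CGJZ]{CGJZ} E. Clader, S. Grushevsky, F. Janda and D. Zakharov, {\it Powers of the theta divisor and relations in the tautological ring}, arXiv:1605.05425.

\bibitem[DM]{DM} C. Deninger and J. Murre, {\it Motivic decomposition of abelian schemes and the Fourier transform}, J. Reine Angew. Math. 422 (1991), 201--219.

\bibitem[DT]{DT} G. C. Drummond-Cole and M. Tavakol, {\it An action of the Polishchuk differential operator via punctured surfaces}, arXiv:1904.07520.

\bibitem[G]{G} E. Getzler, {\it Intersection theory on $\Mb_{1,4}$ and elliptic Gromov-Witten invariants}, J. Amer. Math. Soc. 10 (1997), 973--998.

\bibitem[GP]{GP} T. Graber and R. Pandharipande, {\it Constructions of nontautological classes on moduli spaces of curves}, Michigan Math. J. 51 (2003), 93--109.

\bibitem[J1]{J1} F. Janda, {\it Relations on $\Mb_{g,n}$ via equivariant Gromov-Witten theory of $\mathbb{P}^1$}, arXiv:1509.08421.

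\bibitem[J2]{J2} F. Janda, {\it Frobenius manifolds near the discriminant and relations in the tautological ring}, Lett. Math. Phys. 108 (2018), 1649--1675.

\bibitem[Ke]{Ke} S. Keel, {\it Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. 330 (1992), 545--574.

\bibitem[Ki]{Ki} S. Kimura, {\it Chow groups are finite dimensional, in some sense}, Math. Ann. 331 (2005), 173--201.

\bibitem[L]{L} X. Liu, {\it Relations among universal equations for Gromov-Witten invariants}, arXiv:math/0301161.

\bibitem[LW]{LW} X. Liu and C. Wang, {\it On a tautological relation conjectured by Buryak-Shadrin}, arXiv:2402.14504.

\bibitem[M]{M} S. Morita, {\it Generators for the tautological algebra of the moduli space of curves}, Topology 42 (2003), 787--819.

\bibitem[O]{O} OpenAI, {\it A high-arity counterexample to Pixton completeness in Chow}, preprint, September 2026.

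\bibitem[P]{P} R. Pandharipande, {\it A calculus for the moduli space of curves}, arXiv:1603.05151.

\bibitem[PPZ]{PPZ} R. Pandharipande, A. Pixton and D. Zvonkine, {\it Relations on $\Mb_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. 28 (2015), 279--309.

\bibitem[Pe]{Pe} D. Petersen, {\it The structure of the tautological ring in genus one}, Duke Math. J. 163 (2014), 777--793.

\bibitem[PTY]{PTY} D. Petersen, M. Tavakol and Q. Yin, {\it Tautological classes with twisted coefficients}, arXiv:1705.08875.

\bibitem[Pi]{Pi} A. Pixton, {\it Conjectural relations in the tautological ring of $\Mb_{g,n}$}, arXiv:1207.1918.

\bibitem[R]{R} O. Randal-Williams, {\it Relations among tautological classes revisited}, Adv. Math. 231 (2012), 1773--1785.

\bibitem[Y]{Y} Q. Yin, {\it On the tautological rings of $\mathcal{M}_{g,1}$ and its universal Jacobian}, arXiv:1206.3783.

\end{thebibliography}

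\end{document}
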